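\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Sep}{\mathcal{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\capa}{cap}
\let\le\leqslant
\let\ge\geqslant

\begin{document}

\title{Optimal universal graphs for planarity and excluded minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is a graph with $n$ vertices and $O(n\log n)$ edges in which every $n$-vertex planar graph appears as a spanning subgraph. The number of edges is best possible up to a constant factor. This settles the order of magnitude in a problem studied by Babai, Chung, Erd\H{o}s, Graham, and Spencer in 1982, for which Esperet, Joret, and Morin obtained $n^{1+o(1)}$ edges. The same result holds for every proper minor-closed class and for $k$-planar graphs.
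\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A graph $U$ is \emph{universal} for a family of graphs if each member of the family occurs in $U$ as a subgraph, induced or not. This paper determines, up to a constant factor, how few edges a universal graph for the planar graphs on $n$ vertices can have.

The classical lower bound comes from star forests. For every $j\le n$, the graph $U$ must contain $j$ disjoint stars with $\lfloor n/j\rfloor$ vertices each, so its $j$-th largest degree is at least $\lfloor n/j\rfloor-1$. Summing over $j$ gives $\Omega(n\log n)$ edges. This order of magnitude is attained for trees~\cite{CG83}, where even the leading constant is now known~\cite{HST26}, and for graphs of bounded treewidth~\cite{KKKW,BPP26}. For planar graphs of bounded degree, Bhatt, Chung, Leighton, and Rosenberg~\cite{BCLR89} obtained $O(n\log n)$ edges and Capalbo~\cite{Cap02} obtained $O(n)$.

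Without a degree restriction, the bound $O(n^{3/2})$ of Babai, Chung, Erd\H{o}s, Graham, and Spencer~\cite{BCEGS82} stood until Esperet, Joret, and Morin~\cite{EJM23} used product structure to construct a universal graph with $(1+o(1))n$ vertices and $n\cdot2^{O(\sqrt{\log n\log\log n})}$ edges. They noted that the B-trees of Gawrychowski and Janczewski~\cite{GJ22} lower this to $n\cdot 2^{O(\sqrt{\log n})}$. Recently Rotbart~\cite{Rot26} refined these trees and obtained \emph{induced}-universal graphs with $n(\log n)^{O(1)}$ vertices. His theorems do not bound the number of edges. One may expect his trees to give $n(\log n)^{O(1)}$ edges in the construction of~\cite{EJM23}, but that construction loses several logarithmic factors whichever trees are used.

We show that the star forest bound is the truth, and that no extra vertices are needed.

\begin{theorem}\label{thm:planar}
For every $n\ge1$, some graph with exactly $n$ vertices and $O(n\log n)$ edges is universal for the $n$-vertex planar graphs.
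\end{theorem}

The proof does not use product structure. It needs only sparsity and the existence of cheap separators when the vertices carry arbitrary costs. For a non-negative function $g$ on a finite set, write $g(X):=\sum_{v\in X}g(v)$ and $\|g\|_p:=(\sum_v g(v)^p)^{1/p}$. Let $\Sep_\alpha$ be the family of graphs all of whose subgraphs $H$ satisfy the following two conditions:
\begin{enumerate}[(S1)]
\item $|E(H)|\le\alpha|V(H)|$;
\item for every $c:V(H)\to\R_{>0}$ there is a set $X\subseteq V(H)$ with $c(X)\le\alpha\|c\|_2$ such that each component $D$ of $H-X$ satisfies $\sum_{v\in D}c(v)^2\le\frac12\|c\|_2^2$.
\end{enumerate}

Our main result is the following.

\begin{theorem}\label{thm:main}
For every $\alpha\ge2$ and $n\ge1$, some graph with exactly $n$ vertices and at most $\alpha^{O(1)}\,n\log n$ edges is universal for the $n$-vertex graphs in $\Sep_\alpha$.
\end{theorem}

Separators as in (S2) were found for planar graphs by Djidjev~\cite{Dji00}; see also Gazit and Miller~\cite{GM90}, and Steurer~\cite{Ste06} for a general notion of this kind. The argument of Alon, Seymour, and Thomas~\cite{AST90} extends them to graphs with an excluded minor. Recall that a graph is \emph{$k$-planar} if it has a drawing in the plane with at most $k$ crossings on each edge.

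\begin{theorem}\label{thm:classes}
All $K_t$-minor-free graphs belong to $\Sep_\alpha$ for some $\alpha=O(t^{3/2})$. For $k\ge1$, all $k$-planar graphs belong to $\Sep_\alpha$ for some $\alpha=O(k)$.
\end{theorem}

Theorems~\ref{thm:main} and~\ref{thm:classes} give the next statement, of which Theorem~\ref{thm:planar} is the case $t=5$.

\begin{corollary}\label{cor:minor}
The $n$-vertex $K_t$-minor-free graphs have a universal graph with $n$ vertices and $t^{O(1)}n\log n$ edges. The $n$-vertex $k$-planar graphs have one with $n$ vertices and $(k+1)^{O(1)}n\log n$ edges.
\end{corollary}

The answer is therefore $\Theta(n\log n)$ for every proper minor-closed class that contains the star forests. Esperet, Joret, and Morin asked whether $o(n^{3/2})$ edges suffice for such classes. Dujmovi\'c, Gavoille, Joret, Micek, Morin, and Wood~\cite{DGJMMW26} recently answered this with $n^{1+o(1)}$ vertices and edges, in the stronger induced sense.

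Corollary~\ref{cor:minor} covers the bounded genus, apex-minor-free and $k$-planar graphs treated in~\cite{EJM23}. It does not cover all subgraphs of the strong products considered there, and it says nothing about induced copies; see Section~\ref{sec:conclusion}.

\medskip
\noindent\textbf{Idea of the proof.}
As in~\cite{BCEGS82}, the vertices of the universal graph are grouped into bags indexed by a complete binary tree. A graph is embedded by recursive bisection, each separator being sent to a bag. As in~\cite{BCLR89}, each bisection balances several quantities at once. At a node with $M$ vertices below it, the bag has $O(\sqrt M)$ vertices and we can afford $O(M)$ edges. The bag can thus be a clique, and the difficulty lies in the edges going down. With suitable costs, the $r$-th largest degree in the separator is at most about $M/r^2$. We make two savings for the vertex of rank $r$.

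First, we add $r^{0.99}$ to the weight of each of its neighbours. Only $O(M/r^{0.99})$ positions below the node are allowed to hold a vertex this heavy, and a potential function shows that the added weight does not accumulate along the tree.

Second, we carry the vertex through the next $\frac15\log r$ bisections. Usually its neighbours then lie in only two of the subtrees at that depth. This lets us place it at a position that sees only an $r^{-0.02}$ fraction of those subtrees. (Embedding into a pseudorandom graph by Hall's theorem is familiar from the bounded-degree setting~\cite{ACKRRS01}.) The total cost is $O(\sum_r M/r^{1.01})=O(M)$.

\medskip
\noindent\textbf{Paper organization.}
Section~\ref{sec:prel} proves Theorem~\ref{thm:classes} and prepares a bisection lemma and a covering lemma. Section~\ref{sec:universal} proves Theorem~\ref{thm:main}. The separator theorem for excluded minors is proved in the appendix.

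\section{Preliminaries}\label{sec:prel}

Logarithms are binary. A node of a rooted tree counts as one of its own descendants; the others are its \emph{strict} descendants. Constants hidden by $O(\cdot)$ are absolute.

\subsection{Separators with costs}

The following lemma is the theorem of~\cite{AST90} with costs added. We adapt their proof in Appendix~\ref{app:ast}.

\begin{lemma}\label{lem:ast}
Let $G$ be a $K_t$-minor-free graph, let $c:V(G)\to\R_{>0}$, and let $\mu:V(G)\to\R_{\ge0}$. There is a set $X$ with $c(X)\le t^{3/2}\|c\|_2$ such that each component $D$ of $G-X$ satisfies $\mu(D)\le\frac12\mu(V(G))$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:classes}]
Both classes are closed under taking subgraphs. A $K_t$-minor-free graph has average degree $O(t\sqrt{\log t})$~\cite{Kos84,Tho84}, which gives (S1). Lemma~\ref{lem:ast} with $\mu=c^2$ gives (S2).

Now let $H$ be drawn with at most $k$ crossings per edge. Its edges can be split into $k+1$ crossing-free classes, so $|E(H)|\le3(k+1)|V(H)|$. The same holds for its subgraphs, so $H$ has an orientation with out-degrees at most $6(k+1)$. Given $c$, let $v_e$ be an endpoint of minimum cost of the edge $e$. Charging each edge to its tail gives $\sum_e c(v_e)^2\le6(k+1)\|c\|_2^2$.

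Turn each crossing into a vertex, obtaining a planar graph $H'$. Give the crossing of $e$ and $f$ cost $c(v_e)+c(v_f)$ and measure $\mu=0$. Original vertices keep their cost and get measure $\mu=c^2$. The squared costs in $H'$ sum to at most $\|c\|_2^2+2k\sum_ec(v_e)^2=O(k^2)\|c\|_2^2$. Take a set $X'$ given by Lemma~\ref{lem:ast} for $H'$, and form $X$ by replacing each crossing in $X'$, say of $e$ and $f$, with $v_e$ and $v_f$. The cost does not increase, and each component of $H-X$ lies within a component of $H'-X'$. This proves (S2).
\end{proof}

Applying (S2) recursively gives an ordering that can be cut cheaply at any position.

\begin{lemma}\label{lem:order}
Let $H\in\Sep_\alpha$ and $c:V(H)\to\R_{>0}$. There are an ordering $v_1,\dots,v_m$ of $V(H)$ and sets $Z_1,\dots,Z_m\subseteq V(H)$ such that, for each $j$, we have $v_j\in Z_j$ and $c(Z_j)\le4\alpha\|c\|_2$, and every edge $v_iv_{i'}$ with $i\le j\le i'$ has an endpoint in $Z_j$.
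\end{lemma}

\begin{proof}
We use induction on $m$. Take $X$ as in (S2). List $X$ first, and then the components of $H-X$ one after another, each ordered by induction. For $v_j\in X$ put $Z_j:=X$. For $v_j$ in a component $D$, let $Z_j$ be the union of $X$ and the set that induction provides for $v_j$ in $D$. Its cost is at most $(\alpha+4\alpha/\sqrt2)\|c\|_2\le4\alpha\|c\|_2$.
\end{proof}

\subsection{Bisections}\label{sec:bisect}

We use the continuous form of necklace splitting.

\begin{lemma}[Hobby and Rice~\cite{HR65}]\label{lem:HR}
Given $\ell$ integrable functions on a bounded interval, one can cut the interval at no more than $\ell$ points and colour the pieces red and blue so that each function has the same integral over the two colours.
\end{lemma}

From now on $\alpha\ge2$ is fixed, and
\[
\eps:=\tfrac1{200},\qquad \tau:=2-\eps,\qquad q:=2/\tau,\qquad
\Lambda:=6\alpha,\qquad W:=92\Lambda,\qquad C:=2^{36}\alpha^4 .
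\]
Note that $q>1$. The \emph{potential} of a non-negative function $w$ is
\[
\Phi(w):=2\|w\|_1-\|w\|_q .
\]
It satisfies $\|w\|_q\le\|w\|_1\le\Phi(w)$. If the values of $w$ are increased by a total of $\iota$, then $\Phi(w)$ increases by at most $2\iota$.

The next lemma describes one step of the embedding. The set $A$ is to be embedded in a subtree, with $S\cup F$ going to the top bag. The set $F$ only serves to fill that bag exactly. The set $\Gamma$ consists of vertices from earlier separators that we are still following.

\begin{lemma}\label{lem:split}
Let $G\in\Sep_\alpha$, and let $A,\Gamma\subseteq V(G)$ be disjoint, with $M/2\le|A|\le M$ for some real $M>0$. Let $w:A\to[1,\infty)$ and $\psi:\Gamma\to\R_{>0}$ satisfy $w(A)\le\Lambda M$ and $\psi(\Gamma)\le1$. Let $z$ be an integer with $72\alpha\sqrt M\le z\le144\alpha\sqrt M$, and let $b\in\{24z,24z+1\}$ be such that $|A|-b$ is even and $b\le M/4$. Then there are partitions $A=S\cup F\cup A^1\cup A^2$ and $\Gamma=\Gamma^0\cup\Gamma^1\cup\Gamma^2$ such that:
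\begin{enumerate}[(1)]
\item\label{s:size} $|A^1|=|A^2|=(|A|-b)/2$ and $|S|\le4z$;
\item\label{s:sep} there is no edge between $A^1\cup\Gamma^1$ and $A^2\cup\Gamma^2$, and none between $F$ and $A^1\cup A^2$;
\item\label{s:rank} each vertex of $F$ has weight at most $W$, and the $r$-th heaviest vertex of $S$ has weight at most $Cr^{-\tau}\|w\|_q$;
\item\label{s:pot} $\Phi(w|_{A^j})\le\frac12\Phi(w)-\frac1{2000}\|w\|_q$ for $j\in\{1,2\}$;
\item\label{s:guest} $\psi(\Gamma^1),\psi(\Gamma^2)\le\frac12$ and $\sum_{v\in\Gamma^0}\sqrt{\psi(v)}\le72\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\nu:=\|w\|_q$, and define
\[
c(v):=M^{-1/2}+(w(v)/\nu)^{1/\tau}\quad(v\in A),\qquad c(v):=\sqrt{\psi(v)}\quad(v\in\Gamma).
\]
Each of the three terms has $2$-norm at most $1$, so $\|c\|_2\le3$. Lemma~\ref{lem:order}, applied to $G[A\cup\Gamma]$, gives an ordering $v_1,\dots,v_m$ and sets $Z_j$ of cost at most $12\alpha$.

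Let $f:=b-2z\le23z$. In the induced ordering of $A$ there are at least $|A|/(2f)$ disjoint blocks of $f$ consecutive vertices. One such block $I$ therefore has
\[
w(I)\le 2f\,w(A)/|A|\le4\Lambda f\le Wz.
\]

Represent $v_j$ by the interval $[j-1,j]$. Apply Lemma~\ref{lem:HR} to the four step functions given by the indicator of $A\setminus I$, by $w$, by $w^q$, and by $\psi$, each extended by zero. Let $\theta(v_j)\in[0,1]$ be the red fraction of $[j-1,j]$. For each cut point, mark one index $j$ such that $[j-1,j]$ contains it. Mark also the indices of the first and last vertices of $I$. Let $Z$ be the union of the sets $Z_j$ over the at most six marked indices. Then $c(Z)\le72\alpha$, and hence $|Z\cap A|\le z$.

Outside $Z$, the function $\theta$ takes only the values $0$ and $1$. If an edge $v_iv_{i'}$ with $i<i'$ avoids $Z$, then no index in $[i,i']$ is marked. Its endpoints thus have the same value of $\theta$, and if both lie in $A$, then both or neither lie in $I$.

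Let $\Gamma^0:=\Gamma\cap Z$. Let $\Gamma^1$ and $\Gamma^2$ consist of the vertices of $\Gamma\setminus Z$ with $\theta=1$ and $\theta=0$, respectively. Then (\ref{s:guest}) holds. Split $A\setminus(I\cup Z)$ into $\tilde A^1$ and $\tilde A^2$ in the same way. Since $A\setminus I$ is bisected,
\[
\frac{|A|-b}2=\frac{|A|-f}2-z\le|\tilde A^j|\le\frac{|A|-f}2 .
\]
Obtain $A^j$ from $\tilde A^j$ by deleting its lightest vertices until $(|A|-b)/2$ remain. At most $z$ vertices are deleted. As $|\tilde A^j|\ge M/8$, their total weight is at most $8\Lambda z$. Finally, put
\[
F:=\{v\in I\setminus Z: w(v)\le W\},\qquad S:=A\setminus(F\cup A^1\cup A^2).
\]
Then (\ref{s:sep}) holds. At most $z$ vertices of $I$ have weight above $W$, so $|I\setminus F|\le2z$. Thus $|S|=b-|F|=2z+|I\setminus F|\le4z$, which proves (\ref{s:size}).

For (\ref{s:rank}), we have $w(S\setminus Z)\le w(I)+16\Lambda z\le108\Lambda z$. Also $\nu^{1/\tau}=(\sum_{v\in A}w(v)^q)^{1/2}\ge\sqrt{M/2}$, so $z\le204\alpha\nu^{1/\tau}$. Since $w\ge1$, it follows that
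\[
\sum_{v\in S}w(v)^{1/\tau}\le c(Z)\,\nu^{1/\tau}+w(S\setminus Z)\le2^{18}\alpha^2\nu^{1/\tau}.
\]
The $r$-th heaviest vertex of $S$ therefore has weight at most $(2^{18}\alpha^2/r)^\tau\nu\le Cr^{-\tau}\nu$.

By symmetry, it suffices to prove (\ref{s:pot}) for $j=1$. Put $\nu_1:=\|w|_{A^1}\|_q$. Since $w$ is bisected and $\theta=1$ on $A^1$,
\[
\delta:=\tfrac12w(A)-w(A^1)=\sum_{v\in A\setminus A^1}\theta(v)w(v)\ge0 .
\]
Since $w^q$ is bisected and no weight exceeds $\nu$, we have $\frac12\nu^q-\nu^{q-1}\delta\le\nu_1^q\le\frac12\nu^q$. Hence
\[
\nu_1\,(2^{-1/q}\nu)^{q-1}\ge\nu_1^q\ge\nu^{q-1}(\tfrac12\nu-\delta),
\]
which gives $\nu_1\ge2^{-1/q}\nu-2\delta$. Consequently
\[
\Phi(w|_{A^1})=w(A)-2\delta-\nu_1\le w(A)-2^{-1/q}\nu=\tfrac12\Phi(w)-(2^{-1/q}-\tfrac12)\nu .
\]
It remains to note that $2^{-1/q}-\frac12=\frac12(2^{1/400}-1)>\frac1{2000}$.
\end{proof}

\subsection{Covering pairs by small sets}

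\begin{lemma}\label{lem:cover}
Let $e\ge2$ and $k\ge40e$ be integers, and let $Q$ be a set of size $2^{10e}$. There are subsets $Q_1,\dots,Q_{2^{k+1}}$ of $Q$, of average size $2^{-e}|Q|$, with the following property. Let $(P_v)_{v\in V}$ be two-element subsets of $Q$, not necessarily distinct, such that $|V|\le2^k$ and each element of $Q$ lies in $P_v$ for at most $2^{k-2e-1}$ indices $v$. Then there is an injection $v\mapsto s(v)$ with $P_v\subseteq Q_{s(v)}$ for all $v\in V$.
\end{lemma}

\begin{proof}
Put $r:=2^k$ and $p:=2^{-e}$. Identify $Q$ with a finite field, and fix $R\subseteq Q$ with $|R|=p|Q|$. For each of the $2^{40e}$ polynomials $g$ of degree at most $3$ over $Q$, list the set $g^{-1}(R)$ exactly $2r/2^{40e}$ times. For a uniformly random index $s$, the events $\{a\in Q_s\}$, $a\in Q$, have probability $p$ and are $4$-wise independent. In particular the average size is as claimed.

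Consider $u\ge1$ of the indices $v$, and let $Y$ count those with $P_v\subseteq Q_s$. Then $\mathbb EY=up^2$. Two disjoint pairs are both contained in $Q_s$ with probability $p^4$, and each pair meets at most $rp^2$ of the pairs, itself included. Hence
\[
\mathbb EY^2\le u^2p^4+u\cdot rp^2\cdot p^2\le2urp^4 .
\]
By the Cauchy--Schwarz inequality, $\mathbb P(Y>0)\ge(\mathbb EY)^2/\mathbb EY^2\ge u/(2r)$. So at least $u$ of the $2r$ sets contain one of the chosen pairs, and Hall's theorem applies.
\end{proof}

\section{Universal graphs}\label{sec:universal}

This section proves Theorem~\ref{thm:main}. We define a graph $U_n$, count its edges, and then embed an arbitrary $n$-vertex graph of $\Sep_\alpha$ in it.

\subsection{Definition of the universal graphs}\label{sec:def}

Let $L:=2^{30}\alpha^2$ and $M_i:=n/2^i$, and let $h\ge0$ be the least integer with $M_h\le L$. Let $T$ be the complete binary tree of height $h$, with the root at depth $0$.

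For $0\le i<h$, let $z_i$ be the power of two with $72\alpha\sqrt{M_i}\le z_i<144\alpha\sqrt{M_i}$, and let $K_i:=\log(4z_i)$. Starting from $m_0:=n$, let $b_i\in\{24z_i,24z_i+1\}$ have the parity of $m_i$, and put $m_{i+1}:=(m_i-b_i)/2$. We have $b_i/M_i\le3600\alpha M_i^{-1/2}$ and $M_i>L$ for $i<h$. So the ratios $b_i/M_i$ are less than $\frac14$ and their sum is less than $\frac12$. Since $m_{i+1}/M_{i+1}=m_i/M_i-b_i/M_i$, we obtain
\begin{equation}\label{eq:sizes}
b_i\le M_i/4\quad(i<h),\qquad M_i/2\le m_i\le M_i\quad(i\le h).
\end{equation}
The definition of $K_i$ also gives
\begin{equation}\label{eq:K}
4^{K_i}\le2^{19}\alpha^2M_i .
\end{equation}

For an integer $k\ge0$, put
\[
e_k:=\lfloor k/50\rfloor,\qquad d_k:=10e_k,\qquad\lambda_k:=2^{(1-2\eps)k}=2^{0.99k}.
\]
Let $k_0$ be the least positive integer such that
\begin{equation}\label{eq:k0}
C\sum_{k\ge k_0}2^{-\eps k}\le\frac1{4000}.
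\end{equation}
Then $2^{k_0}=\alpha^{O(1)}$. For $k\ge k_0$ we have $2^{\eps k}\ge C$, and hence
\begin{equation}\label{eq:large}
e_k\ge2\qquad\text{and}\qquad\lambda_k\ge2^{k/4}\ge C^2>\max\{72\alpha,\ W,\ \Lambda L,\ 2^{19}\alpha^2L\}.
\end{equation}
If $k_0\le k\le K_i$, then \eqref{eq:K} and \eqref{eq:large} give $2^{h-i}\ge M_i/L\ge2^k$. In particular $i+d_k<h$.

\medskip
\noindent\textbf{Vertices.}
The vertex set of $U_n$ is a disjoint union of \emph{bags} $B_x$, $x\in V(T)$. The bag of a leaf has $m_h$ vertices, and the bag of a node at depth $i<h$ has $b_i$ vertices. The bags in a subtree rooted at depth $i$ then contain $m_i$ vertices in total. Thus $U_n$ has exactly $n$ vertices.

Let $x$ be a node at depth $i<h$. Inside $B_x$ we choose disjoint \emph{tiers} $B_{x,0},\dots,B_{x,K_i}$ as follows.
\begin{itemize}
\item If $k<k_0$, then $B_{x,k}$ has $2^k$ vertices.
\item If $k\ge k_0$, then $B_{x,k}$ has $2^{k-e_k}$ \emph{wide} vertices and $2^{k+1}$ \emph{narrow} vertices. Apply Lemma~\ref{lem:cover} with $e=e_k$ to the set of the $2^{d_k}$ descendants of $x$ at distance $d_k$. Index the resulting sets $Q_s$ by the narrow vertices $s$.
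\end{itemize}
The tiers fit in the bag, since $\sum_{k\le K_i}3\cdot2^k\le24z_i\le b_i$. The \emph{capacity} of a vertex $s\in B_{x,k}$ is
\[
\capa(s):=C\Lambda M_i\,2^{-\tau k}.
\]
Vertices outside the tiers have capacity $0$.

\medskip
\noindent\textbf{Edges.}
Two distinct vertices $s\in B_x$ and $s'\in B_y$, where $y$ is a descendant of $x$, are joined in each of the following cases:
\begin{enumerate}[(E1)]
\item $y=x$;
\item $y\ne x$ and $s\in B_{x,k}$ with $k<k_0$;
\item $y\ne x$, $s\in B_{x,k}$ with $k\ge k_0$, $\capa(s')\ge\lambda_k$, and one of the following holds:
\begin{enumerate}[(a)]
\item $s$ is wide;
\item $s$ is narrow and the distance from $x$ to $y$ is less than $d_k$;
\item $s$ is narrow and $y$ is a descendant of a node in $Q_s$.
\end{enumerate}
\end{enumerate}
There are no other edges.

\begin{lemma}\label{lem:count}
The graph $U_n$ has at most $\alpha^{O(1)}n\log n$ edges.
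\end{lemma}

\begin{proof}
We first count vertices of large capacity. Fix $\lambda>0$ and put $X_j:=C\Lambda M_j/\lambda$. In a bag at depth $j$, the vertices of capacity at least $\lambda$ lie in the tiers $k'$ with $2^{k'}\le X_j^{1/\tau}$. There are at most $6X_j^{1/\tau}$ of them, and none if $X_j<1$. In a whole subtree rooted at depth $j$, their number is therefore at most
\begin{equation}\label{eq:cap}
\sum_{j'\ge j,\ X_{j'}\ge1}2^{j'-j}\cdot6X_{j'}^{1/\tau}
=6X_j\sum_{j'\ge j,\ X_{j'}\ge1}X_{j'}^{1/\tau-1}=O(X_j),
\end{equation}
because the last sum is geometric and its largest term is at most $1$.

Now fix a node $x$ at depth $i$, and count the edges $ss'$ as above with $s\in B_x$. There are $O(LM_i)$ of type (E1), whether or not $x$ is a leaf, and at most $2^{k_0}M_i$ of type (E2).

For type (E3), fix $k$ with $k_0\le k\le K_i$, and take $\lambda=\lambda_k$, $e=e_k$, $d=d_k$. By \eqref{eq:cap}, case (a) gives $O(2^{k-e}X_i)$ edges. The sets $Q_s$ have total size $2^{k+1-e+d}$ and $X_{i+d}=2^{-d}X_i$, so case (c) also gives $O(2^{k-e}X_i)$ edges.

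For case (b), inequality \eqref{eq:K} and $\lambda_k\le2^k$ imply $X_i\ge2^k$. Hence $X_i^{1/\tau}\le2^{-0.49k}X_i$. Fewer than $2^d\le2^{0.2k}$ nodes $y$ are involved, so the number of edges is at most
\[
2^{k+1}\cdot2^{0.2k}\cdot6\cdot2^{-0.49k}X_i=O(2^{k-e}X_i).
\]

Since $2^{k-e}X_i\le2C\Lambda M_i2^{-k/100}$, summing over $k$ gives $O(C\Lambda M_i)$ edges of type (E3). Thus $x$ accounts for $\alpha^{O(1)}M_i$ edges, and each level of $T$ for $\alpha^{O(1)}n$ edges. For $n\ge2$ there are $O(\log n)$ levels, and for $n=1$ there are no edges.
\end{proof}

\subsection{Decomposing a graph along the tree}\label{sec:decomp}

Fix an $n$-vertex graph $G\in\Sep_\alpha$. Going down from the root, we give each node $x$ of $T$ a set $A_x\subseteq V(G)$, a weight function $w_x$ on $A_x$, and a set $\Gamma_x$ of \emph{guests} disjoint from $A_x$.

The construction also produces pairwise disjoint sets $S_{x,k}\subseteq A_x$. Each guest $v$ at a node $y$ belongs to some $S_{x,k}$ with $k\ge k_0$, where $y$ is a strict descendant of $x$. The \emph{age} of $v$ at $y$ is the distance $a$ from $x$ to $y$. It will satisfy $1\le a\le d_k$, and we put
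\[
\psi_y(v):=2^{a/2-k-d_k/4}.
\]
The following properties are maintained at every node $x$, where $i$ denotes its depth.
\begin{enumerate}[(P1)]
\item $|A_x|=m_i$.
\item $w_x(v)\ge\deg_G(v)+1$ for all $v\in A_x$, and $\Phi(w_x)\le\Lambda M_i$.
\item $\psi_x(\Gamma_x)\le1$.
\end{enumerate}
At the root we take all of $V(G)$, the weights $\deg_G+1$, and no guests. By (S1), the potential is at most $2(2\alpha+1)n\le\Lambda n$.

Let $x$ be a node at depth $i<h$. By (P1)--(P3) and \eqref{eq:sizes}, Lemma~\ref{lem:split} applies to $A_x,\Gamma_x,w_x,\psi_x$ with $M=M_i$, $z=z_i$ and $b=b_i$. Denote the resulting sets by $S_x,F_x,A_x^1,A_x^2,\Gamma_x^0,\Gamma_x^1,\Gamma_x^2$.

Sort $S_x$ by non-increasing weight, and let $S_{x,k}$ consist of the vertices in positions $2^k,\dots,2^{k+1}-1$. As $|S_x|\le2^{K_i}$, only the sets with $k\le K_i$ can be non-empty. By Lemma~\ref{lem:split}(\ref{s:rank}) and (P2),
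\begin{equation}\label{eq:weight}
w_x(v)\le C2^{-\tau k}\|w_x\|_q\le C\Lambda M_i2^{-\tau k}\qquad\text{for all }v\in S_{x,k}.
\end{equation}

For $j\in\{1,2\}$, the $j$-th child $y$ of $x$ receives the set $A_y:=A_x^j$ and the weights
\begin{equation}\label{eq:raise}
w_y(u):=w_x(u)+\sum_{k\ge k_0}\lambda_k\,|N_G(u)\cap S_{x,k}| .
\end{equation}
Its guests are all vertices of the sets $S_{x,k}$ with $k\ge k_0$, together with those vertices of $\Gamma_x^j$ that have not yet reached their maximum age at $x$. (The maximum age of a vertex of $S_{x',k}$ is $d_k$.)

\begin{lemma}\label{lem:invariants}
Each child $y$ of $x$ satisfies {\rm(P1)--(P3)}.
\end{lemma}

\begin{proof}
Property (P1) is Lemma~\ref{lem:split}(\ref{s:size}). For (P2), weights only increase, and a vertex $v\in S_x$ has fewer than $w_x(v)$ neighbours. By \eqref{eq:weight} and \eqref{eq:k0}, the total weight added in \eqref{eq:raise} is at most
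\[
\sum_{k\ge k_0}2^k\cdot C2^{-\tau k}\|w_x\|_q\cdot\lambda_k
=C\|w_x\|_q\sum_{k\ge k_0}2^{-\eps k}\le\frac{\|w_x\|_q}{4000}.
\]
This raises the potential by at most $\|w_x\|_q/2000$. Lemma~\ref{lem:split}(\ref{s:pot}) then gives $\Phi(w_y)\le\frac12\Phi(w_x)\le\Lambda M_{i+1}$.

For (P3), the guests inherited from $\Gamma_x^j$ contribute at most $\sqrt2\cdot\frac12$, by Lemma~\ref{lem:split}(\ref{s:guest}). The new guests contribute at most $\sqrt2\sum_{k\ge k_0}2^{-d_k/4}$. This is less than $\sqrt2/6$ by \eqref{eq:k0}, since $2^{-d_k/4}\le6\cdot2^{-\eps k}$. The total is less than $1$.
\end{proof}

Let $v\in S_{x,k}$ with $k\ge k_0$. We say that $v$ is \emph{lost} if $v\in\Gamma_y^0$ for some descendant $y$ of $x$ at distance less than $d_k$. If $v$ is not lost, then it is a guest at both children of $x$, and from each of them it follows a single downward path until it has age $d_k$. Let $P_v$ be the pair of nodes where these two paths end.

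\begin{lemma}\label{lem:guests}
Let $x$ be a node at depth $i<h$, let $k_0\le k\le K_i$, and let $y$ be a descendant of $x$ at distance $d_k$.
\begin{enumerate}[(1)]
\item At most $2^{k-e_k}$ vertices of $S_{x,k}$ are lost.
\item At most $2^{k-2e_k-1}$ vertices $v\in S_{x,k}$ that are not lost have $y\in P_v$.
\item If $v\in S_{x,k}$ is not lost and has a neighbour in $A_y$, then $y\in P_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $e=e_k$ and $d=d_k=10e$.

(1) Whenever $v\in S_{x,k}$ is a guest at a node $y'$, we have $\psi_{y'}(v)\ge2^{-k-d/4}$. By Lemma~\ref{lem:split}(\ref{s:guest}), the set $\Gamma_{y'}^0$ contains at most $72\alpha\,2^{k/2+d/8}$ vertices of $S_{x,k}$. Fewer than $2^d$ nodes $y'$ are relevant. By \eqref{eq:large}, the number of lost vertices is at most $2^{3k/4+11.25e}$. This is at most $2^{k-e}$, since $e\le k/50$.

(2) Each such $v$ is a guest at $y$ with $\psi_y(v)=2^{d/4-k}$. By (P3), there are at most $2^{k-2.5e}$ of them, and $e\ge2$.

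(3) The vertex $v$ has a neighbour in $A_{y'}$ for every node $y'\ne x$ on the path from $x$ to $y$. It is a guest at the first of these nodes. Suppose it is a guest at such a node $y'\ne y$, and that the path continues to the $j$-th child of $y'$. Then $v\notin\Gamma_{y'}^0$ because $v$ is not lost, and $v\notin\Gamma_{y'}^{3-j}$ by Lemma~\ref{lem:split}(\ref{s:sep}). So $v$ is a guest at that child. By induction, $v$ is a guest at $y$, that is, $y\in P_v$.
\end{proof}

\subsection{Proof of universality}

\begin{lemma}\label{lem:universal}
Every $n$-vertex graph $G\in\Sep_\alpha$ is isomorphic to a subgraph of $U_n$.
\end{lemma}

\begin{proof}
Decompose $G$ as in Section~\ref{sec:decomp}. Put $V_x:=A_x$ if $x$ is a leaf, and $V_x:=S_x\cup F_x$ otherwise. These sets partition $V(G)$, and $|V_x|=|B_x|$ for every $x$.

We define a bijection $\zeta:V(G)\to V(U_n)$ that maps each $V_x$ onto $B_x$. At a leaf, any bijection will do. At any other node $x$, we first map each $S_{x,k}$ injectively into $B_{x,k}$. For $k<k_0$ this is done arbitrarily. For $k\ge k_0$, we send the lost vertices to wide vertices, which is possible by Lemma~\ref{lem:guests}(1). We send the other vertices $v$ to narrow vertices in such a way that $P_v\subseteq Q_{\zeta(v)}$, which is possible by Lemmas~\ref{lem:guests}(2) and~\ref{lem:cover}. The vertices of $F_x$ then take the remaining places in $B_x$. By \eqref{eq:weight},
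\begin{equation}\label{eq:fits}
\capa(\zeta(v))\ge w_x(v)\qquad\text{for all }v\in S_x .
\end{equation}

Let $uv$ be an edge of $G$, with $v\in V_x$ and $u\in V_y$. By Lemma~\ref{lem:split}(\ref{s:sep}), one of $x,y$ is a descendant of the other; say $y$ is a descendant of $x$. If $y=x$, then $\zeta(u)\zeta(v)$ is an edge of type (E1). Otherwise $u\in A_x^1\cup A_x^2$, so $v\notin F_x$, and $v\in S_{x,k}$ for some $k$. If $k<k_0$, then $\zeta(u)\zeta(v)$ is an edge of type (E2).

Suppose that $k\ge k_0$. By \eqref{eq:raise} and \eqref{eq:large},
\[
w_y(u)\ge\lambda_k>\max\{W,\Lambda L\}.
\]
Weights at a leaf are at most $\Lambda M_h\le\Lambda L$, so $y$ is not a leaf. Weights in $F_y$ are at most $W$, so $u\in S_y$. Hence $\capa(\zeta(u))\ge\lambda_k$ by \eqref{eq:fits}.

If $v$ is lost, then case (a) of (E3) applies. If $v$ is not lost and $y$ is at distance less than $d_k$ from $x$, then case (b) applies. In the remaining case, let $y'$ be the node at distance $d_k$ from $x$ on the path to $y$. Then $u\in A_{y'}$, so $y'\in P_v\subseteq Q_{\zeta(v)}$ by Lemma~\ref{lem:guests}(3), and case (c) applies. In all cases $\zeta(u)\zeta(v)\in E(U_n)$.
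\end{proof}

Since $U_n$ has exactly $n$ vertices, Lemmas~\ref{lem:count} and~\ref{lem:universal} prove Theorem~\ref{thm:main}.

\section{Conclusion}\label{sec:conclusion}

The general theorem of~\cite{EJM23} concerns subgraphs of strong products $H\boxtimes P$, where $H$ has bounded treewidth and $P$ is a path. Theorem~\ref{thm:main} does not apply to all of these graphs. To see this, take a grid with $\ell$ rows and $\ell^2$ columns, and for each row add a vertex adjacent to that whole row. This is a subgraph of the strong product of a fan and a path. Give cost $1$ to the grid vertices and cost $\ell$ to the added vertices, so that $\|c\|_2=\sqrt2\,\ell^{3/2}$. A set of cost less than $\ell^2/4$ misses some column and three quarters of the added vertices. It therefore leaves a component carrying more than half of $\|c\|_2^2$, and (S2) fails for large $\ell$. We do not know whether $O(n\log n)$ edges suffice for these products, or for every monotone class with strongly sublinear separators.

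Two questions remain for planar graphs. One is the leading constant, which we have made no attempt to optimize. The other is whether an induced-universal graph can have $O(n)$ vertices and $O(n\log n)$ edges.

\begin{thebibliography}{99}

\bibitem{ACKRRS01}
N.~Alon, M.~Capalbo, Y.~Kohayakawa, V.~R\"odl, A.~Ruci\'nski, and E.~Szemer\'edi.
Near-optimum universal graphs for graphs with bounded degrees.
In \emph{APPROX--RANDOM 2001}, LNCS 2129, pages 170--180, 2001.

\bibitem{AST90}
N.~Alon, P.~Seymour, and R.~Thomas.
A separator theorem for nonplanar graphs.
\emph{J. Amer. Math. Soc.}, 3(4):801--808, 1990.

\bibitem{BCEGS82}
L.~Babai, F.~R.~K. Chung, P.~Erd\H{o}s, R.~L. Graham, and J.~H. Spencer.
On graphs which contain all sparse graphs.
In \emph{Theory and Practice of Combinatorics}, pages 21--26, 1982.

\bibitem{BPP26}
J.~Becker, K.~Panagiotou, and M.~Pasch.
Improved universal graphs for trees.
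arXiv:2602.11840, 2026.

\bibitem{BCLR89}
S.~N. Bhatt, F.~R.~K. Chung, F.~T. Leighton, and A.~L. Rosenberg.
Universal graphs for bounded-degree trees and planar graphs.
\emph{SIAM J. Discrete Math.}, 2(2):145--155, 1989.

\bibitem{Cap02}
M.~Capalbo.
Small universal graphs for bounded-degree planar graphs.
\emph{Combinatorica}, 22(3):345--359, 2002.

\bibitem{CG83}
F.~R.~K. Chung and R.~L. Graham.
On universal graphs for spanning trees.
\emph{J. London Math. Soc.}, s2-27(2):203--211, 1983.

\bibitem{Dji00}
H.~Djidjev.
Partitioning planar graphs with vertex costs: algorithms and applications.
\emph{Algorithmica}, 28:51--75, 2000.

\bibitem{DGJMMW26}
V.~Dujmovi\'c, C.~Gavoille, G.~Joret, P.~Micek, P.~Morin, and D.~R. Wood.
You can have it all: small sparse induced-universal graphs for minor-closed classes.
arXiv:2611.14194, 2026.

\bibitem{EJM23}
L.~Esperet, G.~Joret, and P.~Morin.
Sparse universal graphs for planarity.
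\emph{J. London Math. Soc.}, 2023. arXiv:2010.05779.

\bibitem{GJ22}
P.~Gawrychowski and W.~Janczewski.
Simpler adjacency labeling for planar graphs with B-trees.
In \emph{SOSA 2022}, pages 24--36, 2022.

\bibitem{GM90}
H.~Gazit and G.~L. Miller.
Planar separators and the Euclidean norm.
In \emph{SIGAL 1990}, LNCS 450, pages 338--347, 1990.

\bibitem{HST26}
Z.~He, N.~Salia, and C.~Tompkins.
Universal graphs for spanning trees.
arXiv:2612.11535, 2026.

\bibitem{HR65}
C.~R. Hobby and J.~R. Rice.
A moment problem in $L_1$ approximation.
\emph{Proc. Amer. Math. Soc.}, 16:665--670, 1965.

\bibitem{KKKW}
N.~Kaul, J.~Kim, M.~Kim, and D.~R. Wood.
On universal graphs for trees and tree-like graphs.
Preprint.

\bibitem{Kos84}
A.~V. Kostochka.
Lower bound of the Hadwiger number of graphs by their average degree.
\emph{Combinatorica}, 4:307--316, 1984.

\bibitem{Rot26}
N.~Rotbart.
Tight B-trees for adjacency labeling.
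arXiv:2611.11444, 2026.

\bibitem{Ste06}
D.~Steurer.
Tight bounds for the min-max boundary decomposition cost of weighted graphs.
arXiv:cs/0606001, 2006.

\bibitem{Tho84}
A.~Thomason.
An extremal function for contractions of graphs.
\emph{Math. Proc. Cambridge Philos. Soc.}, 95:261--265, 1984.

\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:ast}}\label{app:ast}

We follow~\cite{AST90}, measuring the length of a path by its cost. Put $R:=\sqrt t\,\|c\|_2$, and suppose that the lemma fails. Then for each set $X$ with $c(X)\le tR$, exactly one component of $G-X$ has measure greater than $\frac12\mu(V(G))$. Let $D(X)$ be its vertex set. Note that $D(X')\subseteq D(X)$ when $X\subseteq X'$.

A \emph{configuration} consists of $k\ge0$ disjoint, connected, pairwise adjacent vertex sets $B_1,\dots,B_k$ and a set $X\subseteq\bigcup_iB_i$, such that $c(X\cap B_i)\le R$ and $D(X)\cap B_i=\emptyset$ for all $i$. Here $k<t$ because $G$ is $K_t$-minor-free, so $D(X)$ is defined. Taking $k=0$ and $X=\emptyset$ gives a configuration. Choose one in which $D:=D(X)$ is smallest, and subject to this $k$ is smallest.

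Let $A_i$ be the set of vertices of $D$ with a neighbour in $B_i$. Each $A_i$ is non-empty, since otherwise we could discard $B_i$ and $X\cap B_i$ without changing $D$. No non-empty connected set $B\subseteq D$ with $c(B)\le R$ meets all the sets $A_i$. Indeed, adding such a set to the list and to $X$ would give a configuration with a smaller $D$. Single vertices have cost at most $R$, so $k\ge2$.

We next find a set $Z\subseteq D$ with $c(Z)\le R$ such that no component of $G[D\setminus Z]$ meets all the sets $A_i$. Form a graph $J$ on $D\times\{1,\dots,k\}$ from $k$ copies of $G[D]$, by joining $(v,i-1)$ to $(v,i)$ whenever $i\ge2$ and $v\in A_i$. Give $(v,i)$ cost $c(v)$. A path in $J$ from $A_1\times\{1\}$ to $D\times\{k\}$ projects to a connected set meeting every $A_i$, so its cost exceeds $R$.

For $u\in V(J)$, let $g(u)$ be the least cost of a path from $A_1\times\{1\}$ to $u$, both ends included. For $\rho\in(0,R]$, put
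\[
Z_\rho:=\{u\in V(J): g(u)-c(u)<\rho\le g(u)\}.
\]
On any path from $A_1\times\{1\}$ to $D\times\{k\}$, the first vertex with $g\ge\rho$ lies in $Z_\rho$. For uniformly random $\rho$, a vertex $u$ lies in $Z_\rho$ with probability at most $c(u)/R$. Hence $c(Z_\rho)\le k\|c\|_2^2/R\le R$ for some $\rho$. Let $Z$ be the projection of this set to $D$. A component of $G[D\setminus Z]$ meeting every $A_i$ would yield a path from $A_1\times\{1\}$ to $D\times\{k\}$ avoiding $Z_\rho$. So $Z$ is as required.

Since $c(X\cup Z)\le(k+1)R\le tR$, the set $D':=D(X\cup Z)$ is defined. It is a component of $G[D\setminus Z]$, so after renumbering we may assume that $D'\cap A_1=\emptyset$. Let $B_1'$ be the component of $G[B_1\cup(D\setminus D')]$ containing $B_1$, and note that $A_1\subseteq B_1'$. Let $D''$ be the component of $G[D\setminus B_1']$ containing $D'$, and put
\[
X':=(X\setminus B_1)\cup(Z\cap B_1').
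\]

Every neighbour of $D''$ outside $D''$ lies in $X\setminus B_1$ or in $B_1'$. Suppose that $u\in D''$ is adjacent to $u'\in B_1'$. Then $u\in D'$, since otherwise $u$ would belong to $B_1'$. As $u\notin A_1$, we have $u'\in D\setminus D'$, and so $u'\in Z$. Thus $D''$ is a component of $G-X'$. It contains $D'$, so $D''=D(X')$.

The sets $B_1',B_2,\dots,B_k$ and $X'$ therefore form a configuration with $D(X')\subseteq D\setminus A_1$. This contradicts the minimality of $D$ and proves Lemma~\ref{lem:ast}. \qed

\end{document}
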